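# A geometric Langlands equivalence over a prism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(A,I)$ be a complete local prism and $C$ a curve of genus $\ge 2$ over $A/I$. We prove a geometric Langlands equivalence for $GL_n$ in which both local systems on $C$ and $D$-modules on $\mathrm{Bun}_n$ are replaced by prismatic crystals with no nilpotence condition. It holds over the locus of smooth spectral curves and, for large $p$, over that of integral ones. For the $q$-de Rham prism it is a Langlands correspondence for $q$-connections on a curve of arbitrary genus $\ge2$.

## 1. Introduction

Throughout, $p$ is a fixed prime.

### 1.1. Subject of this article

V. Drinfeld [D1] showed that the prismatization of $\mathbb G_m$ is the quotient of $\mathbb G_m$ by the Cartier dual of a formal group $H_\Sigma$. This is a spectral description: crystals on $\mathbb G_m$ are controlled by sheaves on a smooth finite-dimensional space which moves with the prism. Drinfeld conjectured, and D. Manam [M] proved, that $H_\Sigma$ has an algebraization. Passing to the algebraization amounts to allowing crystals that are not nilpotent.

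The basic non-abelian spectral description is the geometric Langlands correspondence. Our main result (Theorem 2.6.1) is a prismatic version of it for $GL_n$, over an open part of the Hitchin base. We show that:

- prismatic local systems on $C$ form a *smooth* stack $\mathrm{Loc}$ over $\operatorname{Spf}A$;
- each of them has a canonical Hecke eigen-crystal on $\mathrm{Bun}_n$;
- the universal eigen-crystal identifies quasi-coherent sheaves on $\mathrm{Loc}$ with a localization of the category of crystals on $\mathrm{Bun}_n$.

The proof deforms the known equivalence in characteristic $p$, and uses no Hitchin map over $A$. The obstruction to lifting an eigensheaf lies in degree $2$ of an exterior algebra. The Hecke functor acts on this algebra like a coproduct, and the eigenproperty makes the obstruction primitive. So the obstruction vanishes.

### 1.2. Earlier work

In characteristic $0$ the de Rham correspondence is proved in [GR] and its sequels. In characteristic $p$, Bezrukavnikov and Braverman [BB] treated smooth spectral curves and Groechenig [Gr] treated integral ones; these two results are our input. Other groups, twists and tame ramification appear in [CZ], [T], [Sh], always over a field. The $q$-deformations of Langlands duality in [AFO], [EP] use a shift automorphism of the curve, which does not exist in genus $\geq2$. The idea that $q$-connections need no such automorphism is due to Scholze [Sc]; for its prismatic meaning see [BS], [MT].

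Several ideas are borrowed. Using $\hat W$ to remove nilpotence conditions is the principle of the *sheared prismatization* of Bhatt, Kanaev, Mathew, Vologodsky and Zhang, announced in [BMV]. In §2.2 we give an elementary model which suffices here; we have not compared it with theirs. Deforming the duality of an integrable system is a theme of Arinkin's thesis [Ar]. The primitivity argument imitates Grothendieck's proof that abelian varieties are unobstructed [O, §2.2].

### 1.3. Organization

Definitions and statements are collected in §2. In §3 we establish the general properties of our categories of crystals. In §4 we study the special fiber, and §5 contains the proof of the main theorem.

## 2. Formulations of the main results

### 2.1. Some conventions

Let $(A,I)$ be a prism [BS] such that $A$ is a complete noetherian local ring with algebraically closed residue field $k=A/\mathfrak m$. Choose a generator $\xi$ of $I$, and put $\bar A=A/I$.

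Fix an Artinian quotient $R\neq0$ of $A$. Everything below is compatible with changing $R$, so it takes place over $\operatorname{Spf}A$. The letters $S,T$ denote $R$-algebras, and $S_0:=S/\mathfrak mS$. The *reduction* of an $S$-linear object $\mathcal F$ is $\mathcal F_0:=\mathcal F\otimes_SS_0$.

Categories of sheaves are unbounded derived $\infty$-categories, and functors are derived. The Frobenius twist of a $k$-stack $Y$ is denoted by $Y'$.

### 2.2. The stacks $U^{\rm alg}$

**2.2.1. A ring groupoid.** Let $\hat W\subset W$ be the ideal of Witt vectors whose components are nilpotent and almost all zero. The $\delta$-structure on $A$ gives a homomorphism $\psi:A\to W(R)$. Write
$$\psi(\xi)=[\xi]+V(u).$$
Then $u$ is invertible, because $\delta(\xi)$ is. Put
$$N(T)=\{(z,w)\in\hat W(T)\times W(T)\mid Fz=[\xi^p]w\},\qquad \partial(z,w)=z+V(uw).$$
This is a $W(T)$-module via $a(z,w)=(az,F(a)w)$, and $\partial$ is linear. The expression
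$$\partial(z,w)\cdot(z',w')=\big(zz'+V(u[\xi^p]ww'),\ F\psi(\xi)\,ww'\big)$$
is symmetric. So $N$ is a quasi-ideal in the sense of [D2], and
$$\mathcal R(T):=\operatorname{Cone}(N(T)\to W(T))$$
is a $1$-truncated animated ring. It is an $\bar A$-algebra because $\partial([\xi],1)=\psi(\xi)$.

**2.2.2. Definition.** For a smooth affine $\bar A$-scheme $U$, let $U^{\rm alg}$ be the fpqc sheafification of $T\mapsto U(\mathcal R(T))$.

**2.2.3. Relation to prismatization.** If $\hat W$ is replaced by $W$, then $N$ becomes the fiber product of the maps $F:W\to W$ and $F\psi(\xi):W\to W$. Since $F$ is faithfully flat, the ring stack becomes $\operatorname{Cone}(F\psi(\xi):W\to W)$. The same recipe therefore produces the pullback under $\varphi:A\to A$ of the relative prismatization of $U$ [BL], restricted to $R$. We denote this stack by $U^{\rm pr}$. There is a canonical map $U^{\rm alg}\to U^{\rm pr}$.

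### 2.3. The categories of crystals

**2.3.1. Definition.** For a smooth algebraic stack $Y$ over $\bar A$, put
$$\mathcal D(Y)=\lim_{U\to Y}\operatorname{QCoh}(U^{\rm alg}),$$
where $U$ runs through smooth affine $\bar A$-schemes mapping to $Y$. Let $\mathcal D_S(Y)$ be the category of $S$-modules in $\mathcal D(Y)$. These categories have tensor products and pullbacks $f^*$. We write $f_*$ for the right adjoint of $f^*$.

**Proposition 2.3.2.** *Suppose that $U$ is affine and has étale coordinates $x_1,\dots,x_r$. Let $\tilde U$ be the étale $\mathbb A^r_R$-scheme lifting $U_k$.*

*(i) $\mathcal D(U)$ is the derived category of modules over an $R$-algebra $D_U\supset\mathcal O(\tilde U)$, which is free as a left $\mathcal O(\tilde U)$-module. Its formation commutes with passing to a quotient of $R$.*

*(ii) If $\xi=0$ in $R$, then $D_U$ is the ring of crystalline differential operators on $U_R$, and $f^*$ is the usual pullback. In particular, $\mathcal D_k(Y)$ is the category of crystalline $D$-modules on $Y_k$.*

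*(iii) The functor $\operatorname{QCoh}(U^{\rm pr})\to\mathcal D(U)$ is fully faithful. Its image consists of those $\mathcal F$ for which the $p$-curvature is locally nilpotent on the cohomology of $\mathcal F_0$.*

**Proposition 2.3.3.** *Let $A=W(k)[[\mu]]$, with $\varphi(1+\mu)=q:=(1+\mu)^p$ and $\xi=(q-1)/\mu$. Then $D_U$ is the ring of $q$-differential operators. That is, it has a basis formed by the monomials in commuting elements $\nabla_1,\dots,\nabla_r$, and*
$$\nabla_if=\sigma_i(f)\nabla_i+\nabla_i(f),$$
*where $\sigma_i$ is the automorphism $x_i\mapsto qx_i$ and $\nabla_i(f)$ is the $q$-derivative of $f$.*

These propositions are proved in §§3.3–3.4.

**2.3.4. Remark.** Take $U=\mathbb G_m$ in Proposition 2.3.3. The degree $0$ part of $D_U$ is $R[z]$, where $z=x\nabla$, and $\sigma=1+(q-1)z$. This is the coordinate ring of the algebraization described in [D1], whose group law is $z_1+z_2+(q-1)z_1z_2$. This explains our notation.

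### 2.4. The automorphic side

Let $C$ be a smooth projective curve over $\bar A$ with geometrically connected fibers of genus $g\ge2$. Fix $n\geq1$.

**2.4.1. The Hecke functor.** Let $\mathrm{Bun}$ be the stack of rank $n$ bundles on $C$, *rigidified* by killing scalar automorphisms. It is smooth of relative dimension $n^2(g-1)+1$ and has affine diagonal. Its components $\mathrm{Bun}^d$ are labeled by the degree, and we write $\mathcal F^d:=\mathcal F|_{\mathrm{Bun}^d}$.

Let $\mathrm{Hk}$ be the rigidified stack of triples $(\mathcal V_1\subset\mathcal V_2,x)$ with $\mathcal V_2/\mathcal V_1$ of length one at $x\in C$. Such a triple is sent to $(\mathcal V_1,x)$ and to $\mathcal V_2$ by smooth projective maps $h_1$ and $h_2$. Put
$$\mathbb H=h_{1*}h_2^*[n-1]:\ \mathcal D_S(\mathrm{Bun})\to\mathcal D_S(\mathrm{Bun}\times C).$$

**2.4.2. The Whittaker coefficient.** Let $\mathcal V_0=\bigoplus_{i=0}^{n-1}\Omega_C^{-i}$. The group $G=\operatorname{Aut}(\mathcal V_0)/\mathbb G_m$ is smooth over $\bar A$, and we have a map $i:BG\to\mathrm{Bun}$. For $\mathcal F\in\mathcal D_S(\mathrm{Bun})$, define a complex of $S$-modules
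$$\operatorname{Wh}(\mathcal F)=R\operatorname{Hom}_{\mathcal D(BG)}(\mathcal O,i^*\mathcal F)[-\dim G].$$

**2.4.3. Generic crystals.** Let $B=\bigoplus_{i=1}^nH^0(C'_k,\Omega^{i})$ be the Hitchin base of $C'_k$. Let $B^\circ\subset B$ be one of the following open subsets:

- the locus of smooth spectral curves, with $p$ arbitrary;
- the locus of integral spectral curves, assuming $p>2n^2(g-1)+1$.

Let $M\subset T^*\mathrm{Bun}'_k$ be the preimage of $B^\circ$. It is the relative compactified Picard scheme of the spectral curve, and it is smooth of dimension $2\dim\mathrm{Bun}_k$.

Through its $p$-curvature, a $D$-module on $\mathrm{Bun}_k$ has a support in $T^*\mathrm{Bun}'_k$ (see §3.7). Call it *negligible* if this support misses $M$. Let $\mathcal D(\mathrm{Bun})^\circ\subset\mathcal D(\mathrm{Bun})$ be the full subcategory of objects whose reduction is right orthogonal to all negligible objects.

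### 2.5. The spectral side

Let $\mathrm{Loc}_k$ be the stack of connections of rank $n$ and degree $0$ on $C_k$ whose $p$-curvature has characteristic polynomial in $B^\circ$. Define $\mathrm{Loc}(S)$ to be the groupoid of objects $E\in\mathcal D_S(C)$ with $E_0\in\mathrm{Loc}_k(S_0)$. On each chart $\tilde U_S$, such an $E$ is a vector bundle of rank $n$ with an action of $D_U$.

To $E_0\in\mathrm{Loc}_k(S_0)$, the papers [BB], [Gr] attach a Hecke eigensheaf $\mathcal A_{E_0}\in\mathcal D_{S_0}(\mathrm{Bun})$. We recall it in §4.1 and normalize it in §4.2.

### 2.6. The main theorem

**Theorem 2.6.1.** *(i) $\mathrm{Loc}$ is a smooth algebraic stack of finite type over $R$, with special fiber $\mathrm{Loc}_k$.*

*(ii) For every $E\in\mathrm{Loc}(S)$ there is an object $\mathcal F_E\in\mathcal D_S(\mathrm{Bun})$ whose reduction is isomorphic to $\mathcal A_{E_0}$, together with isomorphisms*
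$$\iota:\mathbb H(\mathcal F_E)\xrightarrow{\sim}\mathcal F_E\boxtimes E,\qquad \nu:\operatorname{Wh}(\mathcal F_E)\xrightarrow{\sim}S.$$
*The triple $(\mathcal F_E,\iota,\nu)$ is unique up to unique isomorphism and commutes with base change.*

*(iii) Let $\mathcal F_{\rm univ}$ be the resulting family over $\mathrm{Loc}$. Then $\mathcal N\mapsto R\Gamma(\mathrm{Loc},\mathcal N\otimes\mathcal F_{\rm univ})$ is an equivalence*
$$\Phi:\operatorname{QCoh}(\mathrm{Loc})\xrightarrow{\ \sim\ }\mathcal D(\mathrm{Bun})^\circ .$$

The proof occupies §5.

**2.6.2. Examples.** (i) For the prism of Proposition 2.3.3, the curve is defined over $W(k)[\zeta_p]$. The theorem identifies sheaves on a moduli stack of $q$-connections on $C$ with generic modules with flat $q$-connection on $\mathrm{Bun}$.

(ii) Let $A=W(k)[[t_0,\dots,t_{3g-3}]]$ with $\varphi(t_i)=t_i^p$ and $\xi=p-t_0$, and let $C$ be the universal deformation of a curve over $k$. Sending the $t_i$ to Teichmüller elements, one gets by base change an $A_{\inf}$-linear correspondence for every curve of genus $g$ over $\mathcal O_{\mathbb C_p}$.

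**2.6.3. Warning.** We prove nothing outside $B^\circ$. For $n>1$ this excludes local systems with nilpotent $p$-curvature, in particular those underlying prismatic $F$-crystals. Also, $\mathbb H$ is the only Hecke functor that we consider.

## 3. Generalities on the categories $\mathcal D_S(Y)$

### 3.1. Dévissage

An $S$-module $\mathcal F$ in a presentable stable $R$-linear category has a finite functorial filtration with graded pieces $\mathcal F_0\otimes_{S_0}(\mathfrak m^iS/\mathfrak m^{i+1}S)$. We will use three consequences.

(a) Reduction is conservative.

(b) If an exact lax $R$-linear functor preserves colimits of $k$-modules, then it preserves all colimits. It is then $R$-linear.

(c) Suppose that a colimit-preserving $R$-linear functor is fully faithful on the category of $k$-modules. Then it is fully faithful, and its image consists of the objects whose reduction is in the image.

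For (c), filter the second argument of $R\operatorname{Hom}$ and use adjunction. Then note that the image is closed under extensions.

### 3.2. The Teichmüller chart

Let $z_0,z_1,\dots$ be the Buium–Joyal coordinates of a Witt vector $z$ (see [D1, Appendix C]). One has
$$(Fz)_i=z_i^p+pz_{i+1},\qquad([a]z)_i=a^{p^i}z_i.$$
By homogeneity, $\hat W$ has the same description in these coordinates as in the usual ones (see [BMV, §2]).

**Lemma 3.2.1.** *Let $a\in W(T)$. The functor of triples $(x,z,w)\in\mathbb A^1\times N$ with $[x]-a=\partial(z,w)$ is an increasing union of closed subschemes $\operatorname{Spec}P_m$, $m\gg0$. Here $P_m$ is a free $T$-module with basis $z_0^{a_0}\cdots z_{m-1}^{a_{m-1}}$, $0\le a_i<p$.*

*Proof.* The equation $[x]-a=z+V(uw)$ expresses $x$ and $w$ as functions of $z$. So our functor is the subfunctor of $\hat W$ given by
$$z_i^p+pz_{i+1}=\xi^{p^{i+1}}w_i(z),\qquad i\ge0.$$
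Take $m$ with $\xi^{p^{m}}=0$ in $R$, and impose $z_i=0$ for $i\ge m$. The equations with $i\ge m$ then hold identically. The remaining ones have the form $f_i=0$, where $f_i\equiv z_i^p\pmod{\mathfrak m}$.

Since $\mathfrak m$ is nilpotent in $R$, the ring $T[z_0,\dots,z_{m-1}]$ is free over the polynomial ring $T[f_0,\dots,f_{m-1}]$ on the stated monomials. So the quotient $P_m$ by the $f_i$ has the required basis. The $z_i$ are automatically nilpotent in $P_m$. ∎

### 3.3. Proof of Proposition 2.3.2

**3.3.1. Étale maps.** The surjection $W(T)\to T_{\rm red}$ kills $\partial N(T)$, and its kernel is a henselian ideal. So if $U_1\to U$ is étale, lifting a point of $U(\mathcal R(T))$ to $U_1$ is the same as lifting its image in $U(T_{\rm red})$.

Thus $U_1^{\rm alg}\to U^{\rm alg}$ is étale, and it is surjective if $U_1\to U$ is. Hence $\mathcal D$ satisfies étale descent, and $\mathcal D(Y)$ can be computed from any smooth atlas. We also get
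$$\tilde U=U^{\rm alg}\times_{(\mathbb A^r)^{\rm alg}}\mathbb A^r_R,$$
where $\mathbb A^r_R$ maps to $(\mathbb A^r)^{\rm alg}$ by the Teichmüller map.

**3.3.2. Proof of (i).** By Lemma 3.2.1, the map $\pi:\tilde U\to U^{\rm alg}$ is a covering. Moreover, $\tilde U\times_{U^{\rm alg}}\tilde U$ is a union of finite free $\tilde U$-schemes, again denoted by $\operatorname{Spec}P_m$.

Pullback along such an ind-finite map has a left adjoint, namely $\mathcal N\mapsto\varinjlim P_m^\vee\otimes_{P_m}\mathcal N_m$, where $\mathcal N_m$ is the restriction of $\mathcal N$ to $\operatorname{Spec}P_m$. This adjoint commutes with base change. Apply [HA, Thm. 4.7.5.2] to the Čech nerve of $\pi$. It shows that $\pi^*$ has a left adjoint $\pi_\natural$, and that
$$\pi^*\pi_\natural\mathcal O=\varinjlim P_m^\vee=:D_U.$$
The functor $\pi^*$ is conservative and preserves colimits. So $\pi_\natural\mathcal O$ is a compact generator, and $\mathcal D(U)$ is the category of modules over the convolution algebra $D_U$. The remaining assertions follow from Lemma 3.2.1.

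**3.3.3. Proof of (ii).** Let $\xi=0$, and use the superscript $(F)$ for the kernel of $F$. Then $N=\hat W^{(F)}\times W$, so $\mathcal R=\operatorname{Cone}(\hat W^{(F)}\to\mathbb G_a)$. Its $\bar A$-algebra structure comes from that of $\mathbb G_a$. Hence $\pi:U_R\to U^{\rm alg}$ is functorial in $U$.

One has $W^{(F)}=\mathbb G_a^\sharp$, and $z_i$ is a unit multiple of the $p^i$-th divided power of $z_0$. So the schemes $\operatorname{Spec}P_m$ are cofinal among the finite order divided power neighborhoods of the diagonal. Thus $D_U$ is the ring of crystalline differential operators.

**3.3.4. Proof of (iii).** The argument of Lemma 3.2.1, with infinitely many variables, shows that $\tilde U\to U^{\rm pr}$ is a flat affine covering. So by §3.1(c) we may assume that $R=k$.

Then $\hat W^{(F)}\to\mathbb G_a$ has image $\alpha_p$ and kernel isomorphic to $\hat W^{(F)}$, and similarly for $W^{(F)}$. Both stacks are therefore gerbes over $U_k'$, neutralized by $U_k\to U'_k$. After this flat base change, Cartier duality identifies our functor with the inclusion of complexes of $\mathcal O[y_1,\dots,y_r]$-modules supported on $y=0$ into all complexes (cf. [Bh, §2.4]). Up to sign, the $y_i$ are the $p$-curvatures. ∎

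### 3.4. Proof of Proposition 2.3.3

Pass to the limit over $R$. Then $D_U$ becomes a topologically free module over a ring in which $(q-1)x_i$ is a nonzerodivisor. Since $[q]-1=\psi(\mu)\psi(\xi)$, we have
$$[qx_i]-[x_i]=\partial\big([x_i]\psi(\mu)\cdot([\xi],1)\big).$$
This defines a section of $\tilde U\times_{U^{\rm alg}}\tilde U$, hence an element $\sigma_i\in D_U$. These elements commute, and $\sigma_if=\sigma_i(f)\sigma_i$.

The coordinates of the section in the $i$-th factor are $z_j=(x_i\xi)^{p^j}\delta^j(\mu)$. Now $\delta^j(\mu)\in\mu A$, because $A\to A/\mu=W(k)$ is a $\delta$-map. Give $z_j$ weight $p^j$. The value of $\sigma_i$ on a monomial of weight $l>0$ is then divisible by $(q-1)x_i\xi^{l-1}$, and its value on $z_0$ is $(q-1)x_i$.

Hence $\sigma_i-1=(q-1)x_i\nabla_i$, where $\nabla_i\in D_U$ and $\nabla_i\equiv\partial/\partial x_i\pmod\xi$. The relations for the $\nabla_i$ follow from those for the $\sigma_i$. The monomials in the $\nabla_i$ form a basis over each $R$ because they do over $k$. ∎

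### 3.5. Direct images

**Lemma 3.5.1.** *Let $f$ be smooth, schematic, quasi-compact and separated. Then $f_*$ preserves colimits, is $R$-linear, and satisfies base change and the projection formula.*

*Proof.* On $k$-modules, $f_*$ is relative de Rham cohomology (use the Spencer resolution), so it has these properties. Apply §3.1. ∎

In particular, $\mathbb H$ commutes with extension of scalars.

### 3.6. Liftings

Call an object of $\mathcal D_S(Y)$ *connective* if it lies in degrees $\le0$ on all charts. By the filtration of §3.1, it suffices to check this for the reduction.

Let $S'\to S$ be a surjection whose kernel $J$ satisfies $J^2=\mathfrak mJ=0$. Then $S'=S\times_{S\oplus J[1]}S$. Connective modules glue along such squares [SAG, Thm. 16.2.0.2]. Applying this to each term of the limit defining $\mathcal D_S(Y)$ gives the usual obstruction theory.

Namely, a connective $\mathcal F\in\mathcal D_S(Y)$ has a class
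$$o(\mathcal F)\in\operatorname{Ext}^2(\mathcal F_0,\mathcal F_0\otimes_{S_0}J),$$
which vanishes if and only if $\mathcal F$ lifts to $S'$. In that case, the set $\operatorname{Def}(\mathcal F)$ of isomorphism classes of liftings is a torsor under the corresponding $\operatorname{Ext}^1$.

Both structures are respected by linear functors, provided the image of $\mathcal F$ is connective. One also has
$$o(\mathcal F\boxtimes E)=o(\mathcal F)\otimes1+1\otimes o(E).\tag{3.1}$$
Indeed, $o(\mathcal F)$ is the class of a first order deformation of $\mathcal F$ over $S\oplus J[1]$, and such classes add under tensor product.

### 3.7. Microlocalization in characteristic $p$

**3.7.1. The gerbe.** Let $Y$ be a smooth $k$-stack with affine diagonal. Let $M\subset T^*Y'$ be an open substack which is a smooth scheme of dimension $2\dim Y$. For a smooth chart $U\to Y$, put $M_U=M\times_{Y'}U'$. We have a projection $\pi_U:M_U\to M$ and a locally closed embedding $i_U:M_U\to T^*U'$.

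Recall that $D_U$ is an Azumaya algebra on $T^*U'$. For $U_1\to U_2$, the pullbacks of $D_{U_1}$ and $D_{U_2}$ to $T^*U_2'\times_{U_2'}U_1'$ are canonically Morita equivalent. The inverse image of $D$-modules is pull-push along this correspondence [BB, §3].

So the algebras $i_U^*D_U$ define a $\mathbb G_m$-gerbe on $M$. On the corresponding twisted sheaves we get a functor
$$\Psi:\operatorname{QCoh}(M)^{\rm tw}\to\mathcal D_k(Y),\qquad\Psi(\mathcal N)_U=i_{U*}\pi_U^*\mathcal N.$$
An object of $\mathcal D_k(Y)$ is negligible if it vanishes near $M_U$ for every $U$.

**Lemma 3.7.2.** *$\Psi$ is fully faithful and preserves colimits. It has a left adjoint $\mathcal F\mapsto\mathcal F|_M$, given on charts by restriction to a neighborhood of $M_U$. Hence its image is the right orthogonal of the negligible objects.*

*Proof.* Let $O_U\subset T^*U'$ be the complement of $(T^*Y'\setminus M)\times_{Y'}U'$. Let $\mathcal C$ be the limit over $U$ of the categories of $D_U|_{O_U}$-modules. Direct image from the $O_U$ embeds $\mathcal C$ into $\mathcal D_k(Y)$. This embedding preserves colimits and is right adjoint to restriction.

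It remains to show that the $t$-exact functor $\operatorname{QCoh}(M)^{\rm tw}\to\mathcal C$ is an equivalence. Both $t$-structures are left and right complete, so it suffices to treat bounded objects. We may assume that $Y$ has an affine atlas $U$, with Čech nerve $U_\bullet$.

Inside $O_U$, the scheme $M_U$ is the zero locus of the map $T^*U'\to T^*(U'/Y')$. Let $\mathcal F$ lie in the heart of $\mathcal C$. On $U\times_YU$, the $p$-curvature of $\mathrm{pr}_1^*\mathcal F_U\simeq\mathrm{pr}_2^*\mathcal F_U$ vanishes along the fibers of $\mathrm{pr}_1$. This says that $\mathcal F_U$ is killed by the ideal of $M_U$. By flat descent, $\mathcal F$ comes from $M$.

Now let $\mathcal N$ be a twisted sheaf on $M$. Full faithfulness amounts to the statement that
$$\mathcal N\to\operatorname{Tot}\ \pi_{U_\bullet*}\,i_{U_\bullet}^!\,i_{U_\bullet*}\,\pi_{U_\bullet}^*\mathcal N$$
is an isomorphism. By the assumption on $\dim M$, the equations of $M_U$ form a regular sequence, with normal bundle the pullback of $\Omega_{U'/Y'}$. So the $s$-th term has $j$-th cohomology sheaf $\mathcal N\otimes_{\mathcal O_{Y'}}\Omega^j_{U'_s/Y'}$.

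After base change to $U'$, the Čech nerve has an extra degeneracy. Hence the resulting complex in $s$ is acyclic for $j>0$ and resolves $\mathcal N$ for $j=0$. ∎

## 4. The special fiber

In this section $S$ is a $k$-algebra.

### 4.1. Recollections on the correspondence in characteristic $p$

**Theorem 4.1.1** ([BB, §§4–5]; [Gr, Thm. 1.1 and Cor. 1.3]). *There is an integer $e$ such that the following hold if $\mathrm{Loc}_k$ is defined using connections of degree $e$.*

*(a) $\mathrm{Loc}_k$ is a $\mathbb G_m$-gerbe over a smooth separated algebraic space $L$ of finite type.*

*(b) There is a twisted coherent sheaf $\mathcal P$ on $\mathrm{Loc}_k\times_BM$ which defines an equivalence $\operatorname{QCoh}(\mathrm{Loc}_k)\simeq\operatorname{QCoh}(M)^{\rm tw}$. This equivalence matches $\mathbb G_m$-weights with connected components of $M$. The sheaf $\mathcal P$ is invertible over the part of $M$ parametrizing line bundles on spectral curves.*

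*(c) Let $\Phi_k$ be the composite of this equivalence with $\Psi$. For $E:\operatorname{Spec}S\to\mathrm{Loc}_k$, put $\mathcal A_E=\Phi_k(E_*\mathcal O)\in\mathcal D_S(\mathrm{Bun})$. Then $\mathbb H(\mathcal A_E)\simeq\mathcal A_E\boxtimes E$, compatibly with base change in $S$.*

**4.1.2. Comparison with the original formulations.** The cited papers allow connections of all degrees and do not rigidify $\mathrm{Bun}$. Their transform matches components of the stack of connections with weights on the stack of Higgs bundles, and we have kept weight $0$. We will see in §5.6 that $e=0$. Until then $\mathrm{Loc}$ is defined using degree $e$.

We have also ind-completed the coherent categories, one weight at a time.

Finally, the preimage under $h_1$ of a chart $U\times C$ is again a chart of $\mathrm{Bun}$, via $h_2$. So $\mathbb H\circ\Psi$ is computed by the formulas of [BB, §3] for $D$-modules on schemes. These give the twisted Hecke correspondence of Higgs bundles used in both papers.

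**4.1.3. Remark.** The object $\mathcal A_E$ is connective. Indeed, for an affine chart $U$, the scheme $M_U\times_B\operatorname{Spec}S$ is affine.

### 4.2. The Whittaker coefficient of $\mathcal A_E$

**Lemma 4.2.1.** *$\operatorname{Wh}(\mathcal A_E)$ is an invertible $S$-module. For every complex $K$ of $S$-modules, $\operatorname{Wh}(\mathcal A_E\otimes_SK)=\operatorname{Wh}(\mathcal A_E)\otimes_SK$.*

*Proof.* The stack $Z=BG_k$ is closed in some open substack $Y\subset\mathrm{Bun}_k$. Its codimension is $\dim B+\dim G$. Let $\delta_Z$ be the $D$-module direct image of $\mathcal O_Z$ to $Y$. By adjunction,
$$\operatorname{Wh}(\mathcal F)=R\operatorname{Hom}(\delta_Z,\mathcal F|_Y)[\dim B].$$

On a chart $U$, the module $\delta_Z$ splits $D_U$ on the conormal bundle to the preimage of $Z'$. So $\delta_Z|_M$ is a twisted line bundle on the smooth scheme $\Lambda=M\times_{\mathrm{Bun}_k'}Z'$. This scheme classifies Higgs fields $\theta$ on $\mathcal V_0$ with characteristic polynomial in $B^\circ$.

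For such a $\theta$, the component $\Omega^{-i}\to\Omega^{-j}\otimes\Omega$ vanishes if $j>i+1$ and is a constant if $j=i+1$. These constants are nonzero, since the spectral curve is integral. So the summand $\mathcal O$ generates $\mathcal V_0$ under $\theta$, and the corresponding sheaf on the spectral curve is the structure sheaf.

Being reduced, $\Lambda$ is therefore the zero section $s:B^\circ\to M$. Along it, $M\to B^\circ$ is smooth of relative dimension $\dim B$, and $\mathcal P$ is invertible. By Lemma 3.7.2, $\operatorname{Wh}(\mathcal A_E\otimes K)$ is computed by $s^!(\mathcal P_S\otimes K)[\dim B]$, untwisted by $\delta_Z|_M$. This is the tensor product of $K$ with an invertible module. ∎

Thus $E\mapsto\operatorname{Wh}(\mathcal A_E)$ is a line bundle on $\mathrm{Loc}_k$. Tensoring $\mathcal P$ by its inverse preserves Theorem 4.1.1. We do this once and for all, so that $\operatorname{Wh}(\mathcal A_E)=S$.

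### 4.3. The action of $\mathbb H$ on Ext groups

Let $E\in\mathrm{Loc}_k(S)$, and put $H^i=\operatorname{Ext}^i(E,E)$. The geometric fibers of $E$ are irreducible. By Schur's lemma and Poincaré duality, $H^0=S$ and $H^2\simeq S$, and all the $H^i$ are projective and commute with base change. The module $H^1$ is the pullback of the tangent bundle of $L$.

**Lemma 4.3.1.** *Let $J$ be an $S$-module.*

*(i) One has*
$$\operatorname{Ext}^*(\mathcal A^d_E,\mathcal A^d_E\otimes J)=\textstyle\bigwedge^*H^1\otimes J,$$
$$\operatorname{Ext}^*(\mathcal A^d_E\boxtimes E,\mathcal A^d_E\boxtimes E\otimes J)=\textstyle\bigwedge^*H^1\otimes H^*\otimes J,$$
*and similarly with two copies of $E$.*

*(ii) On $\operatorname{Ext}^1$, the functor $\mathbb H$ induces $v\mapsto v\otimes1+1\otimes v$.*

*(iii) On $\operatorname{Ext}^2$, its component $\bigwedge^2H^1\otimes J\to H^1\otimes H^1\otimes J$ is injective.*

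*Proof.* Under the fully faithful functor $\Phi_k$, the object $\mathcal A_E^d$ corresponds to a twisted line bundle on the graph of $E$ in $L\times\operatorname{Spec}S$. The graph is regularly embedded, with normal bundle $H^1$. This gives the first formula, compatibly with products. The other formulas follow from Lemma 3.5.1, since $E$ is dualizable.

Let $E_v$ be the deformation of $E$ over $S\oplus J$ with class $v\in H^1\otimes J$. It moves the graph by $v$, so $\mathcal A^d_{E_v}$ also has class $v$. Applying Theorem 4.1.1(c) to $E_v$ gives (ii).

Since $\mathbb H$ respects products, the component in (iii) is $v\wedge w\mapsto v\otimes w-w\otimes v$. This map is split injective in every characteristic. ∎

### 4.4. Removing the diagonal

Let $j:\mathrm{Bun}\times(C^2\setminus\Delta)\to\mathrm{Bun}\times C^2$ be the embedding.

**Lemma 4.4.1.** *Let $\mathcal G=\mathcal A_E^d\boxtimes E\boxtimes E$. The map*
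$$\operatorname{Ext}^i(\mathcal G,\mathcal G\otimes J)\to\operatorname{Ext}^i(j^*\mathcal G,j^*\mathcal G\otimes J)$$
*is bijective for $i\le0$ and injective for $i=1$.*

*Proof.* Put $\mathcal W=\mathcal End(E)\boxtimes\mathcal End(E)$. Let $K$ be the de Rham cohomology complex of $\mathcal W\otimes(\mathcal O(*\Delta)/\mathcal O)\otimes J$ on $C_k^2$. The cone of the restriction map is $R\operatorname{Hom}(\mathcal A^d_E,\mathcal A^d_E\otimes K)$. By Lemma 4.3.1(i), it suffices to show that $H^0(K)=0$.

Let $\kappa$ be the $p$-curvature of $E$. Horizontal sections are killed by the $p$-curvature, and that of $\mathcal O(*\Delta)$ is zero. So the leading term of a horizontal section with a pole of order $m>0$ is an element
$$s\in H^0\big(C_k,\ \mathcal End(E\otimes E)\otimes\Omega^{-m}\otimes J\big)$$
commuting with $\kappa\otimes1$ and $1\otimes\kappa$. We must show that $s=0$.

The group of such $s$ is a left exact functor of $J$ which commutes with filtered colimits. So we may assume that $S$ is of finite type and $J$ is finitely generated. By Krull's theorem we may then assume that $J$ has finite length, and finally that $J=S=k$.

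The spectral cover $\rho:\tilde C\to C'_k$ is generically étale. This is clear if $p>n$. If $\tilde C$ were smooth and $\rho$ inseparable, then $\Omega_{\tilde C}=\Omega_{\tilde C/C_k'}$ would be a quotient of $\rho^*\Omega^{-1}$. This is impossible, since $\tilde C$ has genus $\ge2$.

Hence $\kappa$ has distinct eigenvalues at the generic point, and $s$ is semisimple there. On the other hand, the coefficients of the characteristic polynomial of $s$ are sections of negative line bundles. So $s$ is nilpotent, and therefore zero. ∎

## 5. Proof of Theorem 2.6.1

### 5.1. Rigidity

Let $E\in\mathrm{Loc}(S)$. An *eigen-crystal* for $E$ is an object $\mathcal F\in\mathcal D_S(\mathrm{Bun})$ such that $\mathcal F_0\simeq\mathcal A_{E_0}$ and $\mathbb H(\mathcal F)\simeq\mathcal F\boxtimes E$. It is connective by §4.1.3.

By Lemma 4.2.1 and dévissage, the functor $K\mapsto\operatorname{Wh}(\mathcal F\otimes_SK)$ preserves colimits. So $\operatorname{Wh}(\mathcal F)$ commutes with base change. Its reduction is isomorphic to $S_0$, hence $\operatorname{Wh}(\mathcal F)\simeq S$.

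By Lemmas 4.3.1 and 4.4.1 and dévissage, each of the objects
$$\mathcal F^d,\qquad\mathcal F^d\boxtimes E,\qquad j^*(\mathcal F^d\boxtimes E\boxtimes E)\tag{5.1}$$
has endomorphism ring $S$ and no negative self-extensions.

An automorphism $(\lambda_d)\in\prod_dS^\times$ of $\mathcal F$ changes the components of $\iota$ by the ratios $\lambda_{d+1}/\lambda_d$, and it changes $\nu$ by $\lambda_{\deg\mathcal V_0}$. So $\operatorname{Aut}\mathcal F$ acts simply transitively on the pairs $(\iota,\nu)$.

Thus part (ii) of the theorem reduces to the claim that *an eigen-crystal for $E$ exists and is unique up to isomorphism*. This is clear if $\mathfrak mS=0$. The general case follows by applying the next proposition to the successive quotients $S/\mathfrak m^iS$.

**Proposition 5.1.1.** *Let $S=S'/J$, where $J\subset\mathfrak mS'$ and $\mathfrak mJ=0$. Let $\mathcal F$ be an eigen-crystal for $E\in\mathrm{Loc}(S)$, and fix $\iota:\mathbb H(\mathcal F)\simeq\mathcal F\boxtimes E$.*

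*(i) Both $E$ and $\mathcal F$ lift to $S'$.*

*(ii) For every $E'\in\operatorname{Def}(E)$ there is exactly one $\mathcal F'\in\operatorname{Def}(\mathcal F)$ such that $\iota$ lifts to an isomorphism $\mathbb H(\mathcal F')\simeq\mathcal F'\boxtimes E'$.*

### 5.2. Proof of Proposition 5.1.1(i)

On each component, the reduction of $\iota$ is a scalar multiple of the isomorphism in Theorem 4.1.1(c). So it induces the maps on Ext groups described in Lemma 4.3.1. By functoriality and (3.1),
$$\mathbb H\big(o(\mathcal F^{d+1})\big)=o(\mathcal F^d)\otimes1+1\otimes o(E).$$
The right-hand side has no component in $H^1\otimes H^1\otimes J$. By Lemma 4.3.1(iii), $o(\mathcal F^{d+1})=0$. This holds for all $d$, so the same equality gives $o(E)=0$. ∎

### 5.3. Proof of Proposition 5.1.1(ii)

**5.3.1. Two families of bijections.** The sets $\operatorname{Def}(\mathcal F^d)$ and $\operatorname{Def}(E)$ are torsors under $H^1\otimes J$. By Lemma 4.3.1(i), the map
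$$\boxtimes:\operatorname{Def}(\mathcal F^{d-1})\times\operatorname{Def}(E)\to\operatorname{Def}(\mathcal F^{d-1}\boxtimes E)$$
is bijective. So $\mathbb H$ and $\iota$ define maps
$$a_d:\operatorname{Def}(\mathcal F^d)\to\operatorname{Def}(\mathcal F^{d-1}),\qquad b_d:\operatorname{Def}(\mathcal F^d)\to\operatorname{Def}(E).$$
By Lemma 4.3.1(ii), both are isomorphisms of torsors.

The only candidate for the $d$-th component of $\mathcal F'$ is therefore $b_d^{-1}(E')$. These candidates have the required property provided that
$$b_{d-1}\circ a_d=b_d\quad\text{for all }d.\tag{5.2}$$

**5.3.2. Proof of (5.2).** Let $\mathcal G\in\operatorname{Def}(\mathcal F^d)$. Put
$$E_1=b_d(\mathcal G),\qquad E_2=b_{d-1}a_d(\mathcal G),\qquad\mathcal G'=a_{d-1}a_d(\mathcal G).$$
By Lemma 3.5.1, applying the Hecke functor twice to $\mathcal G$ gives $\mathcal G'\boxtimes E_2\boxtimes E_1$.

By the same lemma, the iterated functor is given by the correspondence of chains $\mathcal V_1\subset\mathcal V_2\subset\mathcal V_3$. Over $C^2\setminus\Delta$, such a chain is determined by $\mathcal V_1\subset\mathcal V_3$ and the ordered pair of points. So the correspondence is symmetric there, and
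$$j^*(\mathcal G'\boxtimes E_2\boxtimes E_1)\simeq j^*(\mathcal G'\boxtimes E_1\boxtimes E_2).$$

Over $S$ this isomorphism becomes an automorphism of the third object in (5.1), with $d$ replaced by $d-2$. So it is a scalar there. After rescaling, it is an isomorphism of liftings.

Let $v=E_2-E_1\in H^1\otimes J$. The difference between our two liftings is the restriction of $1\otimes v\otimes1-1\otimes1\otimes v$. This restriction is zero, so Lemma 4.4.1 gives $v=0$. This proves (5.2), the proposition, and part (ii) of the theorem. ∎

### 5.4. Smoothness of $\mathrm{Loc}$

By flat descent, $\mathrm{Loc}$ is a stack. For $E_1,E_2\in\mathrm{Loc}(S)$, the complex $R\operatorname{Hom}(E_1,E_2)$ commutes with base change by Lemma 3.5.1. It is perfect of amplitude $[0,2]$, because its reduction is. So the functors $\operatorname{Hom}(E_1,E_2)$ and $\operatorname{Isom}(E_1,E_2)$ are affine $S$-schemes of finite presentation.

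Choose a smooth surjection $X_0\to\mathrm{Loc}_k$ with $X_0$ affine, and lift $X_0$ to a smooth affine $R$-scheme $X$. By Proposition 5.1.1 and induction, the map extends to $f:X\to\mathrm{Loc}$. This morphism is affine, finitely presented and surjective.

It remains to check that $f$ is formally smooth. It suffices to consider a square-zero extension $S'\to S$ whose kernel $J$ is killed by $\mathfrak m$. Let $x\in X(S)$, and let $E'$ be a lifting of $f(x)$. Choose any lifting $x'$ of $x$. Then $E'-f(x')\in H^1\otimes J$.

Since $X_0\to L$ is smooth, this difference is the image of a $J$-valued derivation. Changing $x'$ by this derivation, we get $f(x')\simeq E'$. Thus $f$ is a smooth atlas, which proves part (i).

### 5.5. The equivalence

By part (ii), the objects $\mathcal F_E$ form a family over $\mathrm{Loc}$. Let $X_\bullet$ be the Čech nerve of $f$; its terms are affine and flat over $R$. By definition,
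$$\Phi(\mathcal N)=\operatorname{Tot}\big(\mathcal N(X_\bullet)\otimes_{\mathcal O(X_\bullet)}\mathcal F_{\rm univ}(X_\bullet)\big).$$
This functor is exact and lax $R$-linear.

Since $\mathrm{Loc}$ is flat over $R$, the category of $k$-modules in $\operatorname{QCoh}(\mathrm{Loc})$ is $\operatorname{QCoh}(\mathrm{Loc}_k)$. On this category $\Phi$ equals $\Phi_k$, because $\Psi$ preserves limits.

By Theorem 4.1.1 and Lemma 3.7.2, $\Phi_k$ preserves colimits and is fully faithful. Its image is the right orthogonal of the negligible objects. By §3.1(b,c), $\Phi$ is fully faithful with image $\mathcal D(\mathrm{Bun})^\circ$. This proves part (iii).

### 5.6. The degree

It remains to show that the integer $e$ of Theorem 4.1.1 is zero. This integer depends only on the special fiber. So we may take $A=W(k)[[t]]$, with $\varphi(t)=t^p$ and $\xi=p-t$, and let $C$ be any lifting of $C_k$ to $\bar A=W(k)$.

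Take $R=\bar A/p^m$. By §5.4 and Proposition 2.3.2(ii), some bundle of degree $e$ on $C_R$ has a connection. The Atiyah class of its determinant is then zero. Up to sign, this class equals $e\in H^1(C_R,\Omega)=R$. So $p^m$ divides $e$ for every $m$, and $e=0$. ∎
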